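\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\jp}[1]{\langle #1\rangle}
\begin{document}

\begin{center}
{\LARGE\bf Semiclassical Asymptotics for the\\[4pt] Strongly Coupled Maxwell--Dirac System}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
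\end{center}
\vskip 1cm
\begin{center}\textbf{Abstract}\end{center}
\emph{We consider solutions of the three-dimensional Maxwell--Dirac system which are of order $O(1)$ in the semiclassical parameter $\e$. For WKB data containing both electrons and positrons we justify a complete asymptotic expansion, as long as the limiting two-fluid Euler--Maxwell flow stays smooth. For mixed states we prove convergence to the relativistic Vlasov--Maxwell system, on every time interval on which the latter has a smooth solution. The data may be large and the interaction is not regularized. Existence of the quantum solution on these intervals is part of the result.}

\textbf{AMS subject classification:} 81Q20, 35Q41, 35Q83, 35B25
\vskip 1cm

\section{Introduction and Scaling}

The \emph{Maxwell--Dirac system} (MD) couples a relativistic spin $1/2$ field to the electromagnetic field which it generates. In macroscopic, dimensionless variables it reads
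\begin{equation}\label{md0}
\left\{
\begin{aligned}
&i\e\partial_t\psi^\e=\alpha\cdot(-i\e\nabla-A^\e)\psi^\e+\beta\psi^\e+V^\e\psi^\e,\\
&\Box V^\e=|\psi^\e|^2,\qquad \Box A^\e_k=\langle\psi^\e,\alpha^k\psi^\e\rangle,\quad k=1,2,3.
\end{aligned}\right.
\end{equation}
Here $x\in\R^3$, $\Box=\partial_t^2-\Delta$, and $0<\e\le1$ is the \emph{semiclassical parameter}. The potentials are real, and in terms of the Pauli matrices $\sigma^k$,
\[
\beta=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad
\alpha^k=\begin{pmatrix}0&\sigma^k\\ \sigma^k&0\end{pmatrix}.
\]
For a \emph{pure state}, $\psi^\e$ takes values in $\C^4$. For a \emph{mixed state}, $\psi^\e=(\psi_n^\e)_{n\ge1}$ takes values in $\ell^2(\mathbb N;\C^4)$, the occupation numbers being absorbed in the $\psi_n^\e$. The fields are $E=-\partial_tA-\nabla V$ and $B=\curl A$. If the constraints
\begin{equation}\label{gauge}
\partial_tV+\diverg A=0,\qquad \diverg E=\rho:=|\psi|^2
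\end{equation}
hold at $t=0$, then they persist, and $E,B$ solve Maxwell's equations. Our theorems hold with or without \eqref{gauge}.

For fixed $\e$, smooth solutions exist locally in time \cite{Gro}, and globally for small data \cite{FST}. The energy has no sign, so it gives no a priori bound. For large data one therefore has to prove even that the lifespan does not shrink to zero with $\e$.

The strength of the coupling is set by the size of $\psi^\e$. Sparber and Markowich \cite{SM}, using the methods of \cite{DR}, gave a local-in-time WKB analysis for $\psi^\e=O(\sqrt\e)$. The self-consistent potentials are then $O(\e)$, and the rays are those of free particles. We study the \emph{strongly coupled regime}
\[
\psi^\e=O(1),
\]
which was left open in \cite{SM}. Here the self-consistent Lorentz force survives in the limit.

For given potentials, the classical limit of the Dirac equation is treated in \cite{GMMP}, \cite{Sp} and, more recently, in \cite{GLMMS}, \cite{GM3}. In the electrostatic case, the limit of mixed states from Schr\"odinger--Poisson to Vlasov--Poisson goes back to \cite{LP}, \cite{MM}. For MD, a combined nonrelativistic and classical limit to Vlasov--Poisson is proved in \cite{MS}. With a dynamical Maxwell field in the limit, the closest results concern other equations. Salvi \cite{Sa} and Ben-Porat \cite{BP} derive one-fluid Euler--Maxwell systems from the Klein--Gordon--Maxwell and Maxwell--Schr\"odinger equations, by modulating their positive energies. Leopold and Saffirio \cite{LS} derive a regularized Vlasov--Maxwell system from the Maxwell--Schr\"odinger equations with extended charges. The derivation of the relativistic Vlasov--Maxwell system from MD is stated as an open problem in \cite{GLMMS}.

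We prove two results.

\emph{Pure states} (Theorem \ref{thB}). WKB solutions of order $O(1)$, with one electronic and one positronic phase, exist and have a complete expansion on every interval $[0,T]$ on which the limiting two-fluid system has a smooth solution. Data with a single phase need no polarization or other preparation. The regime of \cite{SM} is the case in which the leading amplitude vanishes.

\emph{Mixed states} (Theorem \ref{thC}). Under uniform bounds on the data, weak convergence of the initial Wigner functions implies convergence to the relativistic Vlasov--Maxwell system, as long as its solution is smooth. Caustics are no obstruction, and the initial coherence between electrons and positrons may be of order one. For well-prepared data the rate is $O(\e)$. Combined with the global regularity theorem of the preprint \cite{OA}, this gives the limit for all times in the case of electrons.

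We do not treat pure states beyond caustics, or with more than two phases.

In both cases the difficulty is that a change of the potentials acts on the spinor with a factor $1/\e$. Both proofs use the fact that massive particles do not resonate with light. For pure states we remove the singular terms by a separate gauge transformation for each species. For mixed states we prove a quantum version, uniform in $\e$, of the nonresonant smoothing known for Vlasov--Maxwell from \cite{GS}, \cite{KS}, \cite{BGP}.

Section 2 contains notation and two energy estimates. In Section 3 we introduce the ansatz and the limiting fluid system. The approximate solution is built in Section 4, and its stability is proved in Section 5. Sections 6 and 7, which do not depend on Sections 3--5, deal with mixed states.

\section{Preliminaries}

Greek indices run from $0$ to $3$, Latin ones from $1$ to $3$, and repeated indices are summed. We write $\partial=(\partial_t,\nabla)$, and $\partial^{\le j}u$ for all space-time derivatives of $u$ of order at most $j$. The $L^2$ norm is $\|\cdot\|$, and $\|u\|_{H^s_\e}=\sum_{j\le s}\|(\e\nabla)^ju\|$. Braces $\{\cdot,\cdot\}$ denote the anticommutator. The notation $u^\e\sim0$ means that every derivative of $u^\e$ is $O(\e^\infty)$, locally uniformly. Asymptotic series are understood in $C^\infty$. Constants never depend on $\e$.

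Set $\alpha^0=I$, $\alpha(c)=\alpha^\mu c_\mu$, $\alpha_0=I$, $\alpha_k=-\alpha^k$, and
\[
\A=(\A_\mu)=(V,-A),\qquad J_\mu(\psi,\psi')=\langle\psi,\alpha_\mu\psi'\rangle,
\]
the scalar product being antilinear in the first slot. Then \eqref{md0} becomes
\begin{equation}\label{md}
\mathbb D_\A\psi:=\alpha^\mu(\e\partial_\mu+i\A_\mu)\psi+i\beta\psi=0,\qquad \Box\A=J(\psi,\psi).
\end{equation}
The symbol $\D(p)=\alpha\cdot p+\beta$ has the double eigenvalues $\pm\lambda(p)$, where $\lambda(p)=\jp p=\sqrt{1+|p|^2}$. The spectral projectors and the group velocities are
\[
\Pi_\pm(p)=\frac12\Big(I\pm\frac{\D(p)}{\lambda(p)}\Big),\qquad \omega_\pm(p)=\pm\frac p{\lambda(p)}.
\]
From $\{\alpha^k,\D(p)\}=2p_k$ we get
\begin{equation}\label{alg}
\{\alpha^k,\Pi_\pm\}=\alpha^k+\omega_{\pm,k},\qquad \Pi_\pm\alpha^k\Pi_\pm=\omega_{\pm,k}\Pi_\pm .
\end{equation}
We fix smooth isometries $e_\pm(p):\C^2\to\ran\Pi_\pm(p)$, by multiplying $\Pi_+(p)(z,0)^\top$ and $\Pi_-(p)(0,z)^\top$ by $(2\lambda/(\lambda+1))^{1/2}$.

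All data are smooth, and the initial spinors are supported in a fixed ball $|x|\le r_0$. No decay of the potentials is required. Indeed, fix $T$ and cut off their Cauchy data outside $|x|\le r$, where $r>r_0+2T$. On $[0,T]$ this leaves $\psi$ unchanged, and changes $\A$ by a free wave which vanishes for $|x|\le r-T$. The same is true for the limit systems below. Since our conclusions are local in $x$, \emph{we assume in the proofs that all data are supported in a fixed ball}.

\begin{lemma}\label{tame}
For pure or mixed states, \eqref{md} has a unique maximal smooth solution. It can be continued as long as $I(t)=\int_0^t(\|\psi\|_\infty+\|\partial\A\|_\infty)\,dt'$ stays bounded. For $s\in\mathbb N$, the quantity $\mathcal N_s=\|\psi\|_{H^s_\e}+\|\partial\A\|_{H^s_\e}$ satisfies $\mathcal N_s(t)\le C_s\mathcal N_s(0)e^{C_sI(t)}$.
\end{lemma}

\begin{proof}
Picard iteration gives local solutions $(\psi,\A,\partial_t\A)\in H^s\times H^{s+1}\times H^s$ for $s\ge2$. The potential term is hermitian, so only its commutators enter the energy estimate. Moser's inequalities, which also hold for Hilbert-valued functions, give for $1\le j\le s$
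\begin{gather*}
\e^{-1}\|[(\e\nabla)^j,\A]\psi\|\le C\big(\|\nabla\A\|_\infty\|\psi\|_{H_\e^{j-1}}+\|\psi\|_\infty\|\nabla\A\|_{H^{j-1}_\e}\big),\\
\|J(\psi,\psi)\|_{H^s_\e}\le C\|\psi\|_\infty\|\psi\|_{H^s_\e}.
\end{gather*}
Gronwall's lemma yields the bound, and hence the continuation criterion.
\end{proof}

The next lemma says that integrating a wave along a timelike vector field gains one derivative. This device is known from the theory of relativistic dust, see \cite{FB}, \cite{Sa}. For $X=\partial_t+v\cdot\nabla$ we write $b(X)=b_0+v_kb_k$.

\begin{lemma}\label{gain}
Let $v$ have bounded derivatives of all orders on $[0,T]\times\R^3$, with $\sup|v|<1$. Let $\theta,b$ be smooth and compactly supported, with $X\theta+b(X)=0$. If $\theta$, $b$, $\partial_tb$ vanish at $t=0$, then for $s\ge0$ an integer
\[
\|\partial^{\le2}\theta(t)\|_{H^s}+\|\partial^{\le1}b(t)\|_{H^s}\le C\int_0^t\|\Box b\|_{H^s}\,dt',
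\]
where $C$ depends only on $s$, $T$ and the bounds on $v$.
\end{lemma}

\begin{proof}
Call the integral $I(t)$ and put $m(t)=\|\partial^{\le2}\theta(t)\|_{H^s}$, so that $m(0)=0$. The wave energy estimate bounds $\partial^{\le1}b$, and thus $\partial^{\le1}X\theta$, by $CI$ in $H^s$. From $X\Box\theta=-\Box(b(X))+[X,\Box]\theta$ and integration in time,
\[
\|\Box\theta\|_{H^s}+\|\partial^{\le1}\theta\|_{H^s}\le C\Big(I+\int_0^tm\Big).
\]
Modulo multiples of $\partial X\theta$ and $\nabla\theta$, we have $\partial_t\nabla\theta=-v_k\partial_k\nabla\theta$ and $\Box\theta=-(\delta_{kl}-v_kv_l)\partial_k\partial_l\theta$. The last operator is uniformly elliptic. Hence $m\le C(I+\int_0^tm)$, and Gronwall's lemma applies.
\end{proof}

\section{Two-Phase Ansatz and the Eikonal Equations}

At strong coupling the electronic and positronic phases $\phi_\pm$ are no longer opposite. Put
\[
\vartheta=\tfrac12(\phi_+-\phi_-),\qquad \phi^{(m)}=\tfrac12(\phi_++\phi_-)+m\vartheta,
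\]
so that $\phi^{(\pm1)}=\phi_\pm$. We look for pure states of the form
\begin{equation}\label{ansatz}
\psi_a=\sum_{m\text{ odd}}u_me^{i\phi^{(m)}/\e},\qquad
\A_a=\bar\A+\e^2\sum_{n\ne0\text{ even}}\B_ne^{in\vartheta/\e}.
\end{equation}
Here $u_m$, $\bar\A=(\bar V,-\bar A)$ and $\B_n=\overline{\B_{-n}}$ are power series in $\sqrt\e$ with smooth coefficients. As in Grenier's method \cite{Gr}, the real phases are expanded too. We write
\[
p_\pm=\nabla\phi_\pm-\bar A,\qquad X_\pm=\partial_t+\omega_\pm(p_\pm)\cdot\nabla,\qquad L_m=\alpha(d\phi^{(m)}+\bar\A)+\beta .
\]
To leading order the Dirac equation is $L_mu_m=0$. If $\partial_t\phi_\pm+\bar V\pm\lambda(p_\pm)=0$, then
\begin{equation}\label{L1}
L_{\pm1}=\mp2\lambda(p_\pm)\Pi_\mp(p_\pm),
\end{equation}
so the principal part of $u_{\pm1}$ is $a_\pm:=e_\pm(p_\pm)z_\pm$, with $z_\pm\in\C^2$. By \eqref{alg},
\[
e_\pm^*\alpha^\mu\partial_\mu a_\pm=(X_\pm+\Gamma_\pm)z_\pm,\qquad \Gamma_\pm:=e_\pm^*\alpha^\mu\partial_\mu\big(e_\pm(p_\pm)\big),
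\]
and $\Gamma_\pm+\Gamma_\pm^*=\diverg(\omega_\pm(p_\pm))$. The leading term of $Z:=(\phi_\pm,z_\pm,\bar\A)$ will solve
\begin{equation}\label{fluid}
\left\{
\begin{aligned}
&\partial_t\phi_\pm+\bar V\pm\lambda(p_\pm)=0,\\
&(X_\pm+\Gamma_\pm)z_\pm=0,\\
&\Box\bar\A=\textstyle\sum_\pm|z_\pm|^2\,(1,-\omega_\pm(p_\pm)).
\end{aligned}\right.
\end{equation}
In particular, $\rho_\pm=|z_\pm|^2$ and $p_\pm$ obey the pressureless \emph{two-fluid Euler--Maxwell equations}
\begin{equation}\label{euler}
X_\pm\rho_\pm=-\rho_\pm\diverg(\omega_\pm(p_\pm)),\qquad X_\pm p_\pm=E+\omega_\pm(p_\pm)\times B .
\end{equation}

\begin{definition}
Let $K_\pm\subset\R^3$ be compact. A \emph{smooth solution} of \eqref{fluid} on $[0,T]$ is a function $Z\in C^\infty([0,T]\times\R^3)$ with the following properties. The amplitude $z_\pm(0)$ is supported in $K_\pm$, the last two equations hold everywhere, and the eikonal equation for $\phi_\pm$ holds near the tube $\T_\pm$ swept out by $K_\pm$ under the flow of $X_\pm$.
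\end{definition}

Thus caustics outside the tubes play no role, and the phases may be cut off for large $|x|$.

\begin{lemma}
For all smooth initial values of $\phi_\pm,z_\pm,\bar\A,\partial_t\bar\A$, with $z_\pm(0)$ supported in $K_\pm$, there is a smooth solution of \eqref{fluid} on some interval $[0,T]$, $T>0$.
\end{lemma}

\begin{proof}
We use Leray's theorem \cite{Le}, see also \cite[Appendix IV]{CB}. It gives a local smooth solution of the Cauchy problem for a system $h_Iu_I=g_I$ under the following conditions. Each $h_I$ is a scalar operator of order $m_I-n_I$, strictly hyperbolic with respect to $t$. Its coefficients and $g_I$ are smooth functions of the derivatives of the $u_K$ of order at most $m_K-n_I-1$.

Write $\bar\A=\A^++\A^-$ and supplement \eqref{euler} by
\[
X_\pm\Box\A^\pm=X_\pm\big(\rho_\pm(1,-\omega_\pm(p_\pm))\big),
\]
where the right side is expressed through \eqref{euler} as a function of $\rho_\pm$, $p_\pm$, $\nabla p_\pm$, $\partial\bar\A$. The operator $X_\pm\Box$ is strictly hyperbolic because $|\omega_\pm|<1$. Leray's conditions hold with $(m_I,n_I)=(4,1)$, $(3,2)$, $(2,1)$ for $\A^\pm$, $p_\pm$, $\rho_\pm$ respectively. Choose $\partial_t^2\A^\pm(0)$ so that $\Box\A^\pm=\rho_\pm(1,-\omega_\pm)$ at $t=0$. This identity is then transported.

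With $\bar\A$ known, solve the eikonal equations by characteristics for a short time, and then the linear equations for $z_\pm$. Uniqueness for \eqref{euler} with given fields shows that $\nabla\phi_\pm-\bar A=p_\pm$ and $|z_\pm|^2=\rho_\pm$.
\end{proof}

\section{Oscillations and Transport along Rays}

We first show that no other harmonic in \eqref{ansatz} is resonant, however strong the field. Let $Q(\pi)=\pi_0^2-\pi_k\pi_k$.

\begin{lemma}\label{nonres}
Wherever both eikonal equations hold, $Q(d\vartheta)\ge1$ and $\det L_m=(m^2-1)^2Q(d\vartheta)^2$.
\end{lemma}

\begin{proof}
We have $d\phi_\pm+\bar\A=(\mp\lambda(p_\pm),p_\pm)$. Hence
\[
4Q(d\vartheta)=2+2\big(\lambda(p_+)\lambda(p_-)+p_+\cdot p_-\big)\ge4 .
\]
Next, $\det L_m=(Q(d\phi^{(m)}+\bar\A)-1)^2$. The expression in parentheses is a quadratic polynomial in $m$, with roots $\pm1$ and leading coefficient $Q(d\vartheta)$.
\end{proof}

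Inserting \eqref{ansatz} into \eqref{md} and separating the harmonics gives
\begin{gather}
L_mu_m=\e r_m,\qquad r_m:=i\alpha^\mu\partial_\mu u_m-\e\sum_n\alpha(\B_n)u_{m-n},\label{p1}\\
\big(-n^2Q(d\vartheta)+in\e(2\partial_t\vartheta\,\partial_t-2\nabla\vartheta\cdot\nabla+\Box\vartheta)+\e^2\Box\big)\B_n=\sum_mJ(u_m,u_{m+n}),\label{p2}\\
\Box\bar\A=\sum_mJ(u_m,u_m).\label{p3}
\end{gather}
We consider two classes of data. In both, all prescribed amplitudes and potentials have expansions in powers of $\sqrt\e$, starting at order $O(1)$.
\begin{itemize}
\item[(I)] \emph{One initial phase.} Here $\psi^\e(0)=\chi^\e e^{i\phi_I/\e}$, where $\chi^\e\sim\sum\e^{j/2}\chi_j$ is an arbitrary $\C^4$-valued amplitude supported in $K_+=K_-$. The expansions of $\A^\e(0)$ and $\partial_t\A^\e(0)$ are arbitrary too. The associated data for \eqref{fluid} are $\phi_\pm=\phi_I$, $z_\pm=e_\pm^*\chi_0$, and the leading terms of $\A^\e(0),\partial_t\A^\e(0)$.
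\item[(II)] \emph{Two initial phases.} We prescribe arbitrary $\e$-independent phases $\phi_\pm(0)$, and arbitrary expansions of $\bar\A(0)$, $\partial_t\bar\A(0)$ and $z_\pm(0)$, the last supported in $K_\pm$. The Cauchy data for \eqref{md} are, up to terms $\sim0$, those of the resulting ansatz \eqref{ansatz}.
\end{itemize}

\begin{theorem}\label{thA}
Let data of type (I) or (II) be given, and let $Z_0$ be a smooth solution of \eqref{fluid} on $[0,T]$ with the associated initial values. Then there is a pair $(\psi_a,\A_a)$ of the form \eqref{ansatz}, with $Z\sim\sum_{j\ge0}\e^{j/2}Z_j$, which takes the given data up to terms $\sim0$ and satisfies
\[
\mathbb D_{\A_a}\psi_a\sim0,\qquad \Box\A_a-J(\psi_a,\psi_a)\sim0\qquad\text{on }[0,T]\times\R^3 .
\]
The amplitudes $u_{\pm1}=a_\pm+O(\e)$ are supported in $\T_\pm$. The remaining $u_m$ contribute $O(\e^2)$.
\end{theorem}

\begin{proof}
We work with formal series and require the eikonal equations to hold at every positive order. They then hold to all orders near $\T_\pm$. By \eqref{L1} and Lemma \ref{nonres}, equation \eqref{p1} follows from
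\begin{equation}\label{slave}
u_{\pm1}=a_\pm\mp\frac{\e}{2\lambda(p_\pm)}\Pi_\mp(p_\pm)r_{\pm1},\qquad u_m=\e L_m^{-1}r_m\quad(|m|\ge3),
\end{equation}
together with $e_\pm^*r_{\pm1}=0$.

Suppose that $Z$ is given, with $z_\pm$ supported in $\T_\pm$. Then \eqref{slave} and \eqref{p2} determine $u_m$ and $\B_n$ recursively, and their coefficients of order $\e^{j/2}$ involve only $Z_0,\dots,Z_j$. By induction, finitely many harmonics occur at each order, $\B_{-n}=\overline{\B_n}$, and $u_{\pm1}$ is supported in $\T_\pm$. All other $u_m$ and all $\B_n$ are supported in $\T_+\cap\T_-$, where Lemma \ref{nonres} permits the divisions. Using \eqref{slave} twice shows that $u_m=O(\e^2)$ for $|m|\ge3$.

It remains to solve the eikonal equations, $e_\pm^*r_{\pm1}=0$ and \eqref{p3}. These agree with \eqref{fluid} up to terms carrying a factor $\e$. So for $j\ge1$ the coefficient $Z_j=(\theta_\pm,\zeta_\pm,b)$ has to solve the linearized system
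\begin{equation}\label{lin}
\left\{
\begin{aligned}
&X_\pm\theta_\pm+b(X_\pm)=g_{1,\pm},\\
&(X_\pm+\Gamma_\pm)\zeta_\pm=l_\pm\big(\partial^{\le1}(b+d\theta_\pm)\big)+g_{2,\pm},\\
&\Box b=\textstyle\sum_\pm l'_\pm(\zeta_\pm,b+d\theta_\pm)+g_3 .
\end{aligned}\right.
\end{equation}
Here $X_\pm,\Gamma_\pm$ are evaluated at $Z_0$, the maps $l_\pm,l'_\pm$ are real-linear with smooth coefficients, and the sources depend only on $Z_0,\dots,Z_{j-1}$. Both $l_\pm$ and $g_{2,\pm}$ are supported in $\T_\pm$.

To solve \eqref{lin} with given data, start from a function $g$. Solve $\Box b=g$, then the first line, then the second, and let $g'$ be the right side of the third. For the differences arising from two choices of $g$, Lemma \ref{gain} and the transport estimate give
\[
\|\delta g'(t)\|_{H^s}\le C_s\int_0^t\|\delta g\|_{H^s}\,dt' .
\]
Hence the iteration $g\mapsto g'$ converges in $C([0,T];H^s)$ for every $s$. The equations give smoothness in $t$, and $\zeta_\pm$ is supported in $\T_\pm$.

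In case (II) the data for \eqref{lin} are prescribed. In case (I) we take $\phi_\pm(0)=\phi_I$, so that $\vartheta(0)=0$. The initial conditions become
\[
\sum_mu_m=\chi^\e,\quad \bar\A+\e^2\sum_n\B_n=\A^\e,\quad
\partial_t\bar\A+\e\sum_n(in\partial_t\vartheta+\e\partial_t)\B_n=\partial_t\A^\e .
\]
At $t=0$ we have $p_+=p_-$, so $(e_+,e_-)$ is unitary. Thus these relations determine the data of $Z_j$ from $Z_0,\dots,Z_{j-1}$.

Finally, we sum the series for $Z$ and for the periodic profiles $\sum u_me^{im\tau}$, $\sum\B_ne^{in\tau}$ by Borel's lemma. Using cutoffs in $\e$ only preserves supports and reality.
\end{proof}

\section{Stability}

From now on $Z$ is the summed, $\e$-dependent function, and $p_\pm,X_\pm,a_\pm$ are computed from it. These are bounded in $C^\infty$, and \eqref{L1} holds on $\T_\pm$ up to $O(\e^\infty)$. For small $\e$ we have $Q(d\vartheta)\ge\frac12$ near $\T_+\cap\T_-$. Put $\mathbb D=\mathbb D_{\A_a}$ and $\psi_\pm=u_{\pm1}e^{i\phi_\pm/\e}$. By Theorem \ref{thA} and \eqref{p1}, in $L^\infty$,
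\begin{equation}\label{struct}
\psi_a=\psi_++\psi_-+O(\e^2),\qquad \mathbb D\psi_\pm=O(\e^2),\qquad \A_a=\bar\A+O(\e^2).
\end{equation}
A direct energy estimate for the linearized system allows exponential growth in a negative power of $\e$. The next lemma reduces the loss to a factor $1/\e$. It is a transparency property in the spirit of \cite{JMR}, \cite{Je}.

\begin{lemma}\label{linstab}
Let $w$ and $b$ be smooth and compactly supported, with $b$ real and with vanishing Cauchy data. Suppose that
\[
\mathbb Dw+i\alpha(b)\psi_a=f,\qquad \Box b-2\re J(\psi_a,w)=g .
\]
Then for small $\e$ and $0\le t\le T$,
\[
\e\|w(t)\|+\|\partial^{\le1}b(t)\|\le C\int_0^t\big(\e^{-1}\|f\|+\|g\|\big)\,dt' .
\]
\end{lemma}

\begin{proof}
Define real functions $\theta_\pm$ and a splitting $b=b'+b''$ by
\[
X_\pm\theta_\pm+b'(X_\pm)=0,\quad\theta_\pm(0)=0,\qquad
b''=\frac{\e(\theta_+-\theta_-)}{2Q(d\vartheta)}\im J(\psi_-,\psi_+).
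\]
This is a linear transport system for $(\theta_+,\theta_-)$, and $b'$ has vanishing Cauchy data. Put $c_\pm=b'+d\theta_\pm$. Since $c_\pm(X_\pm)=0$, \eqref{alg} gives $\Pi_\pm(p_\pm)\alpha(c_\pm)a_\pm=0$. By \eqref{L1}, the vector
\[
v_\pm=\pm\frac{\alpha(c_\pm)a_\pm}{2\lambda(p_\pm)}
\]
therefore satisfies $L_{\pm1}v_\pm=-\alpha(c_\pm)a_\pm+O(\e^\infty)v_\pm$. Define $\tilde w$ and $\mathcal E$ by
\begin{gather*}
w=\tilde w+\sum_\pm\Big(\frac i\e\theta_\pm\psi_\pm+v_\pm e^{i\phi_\pm/\e}\Big),\\
\mathcal E=\|\tilde w\|+\|\partial^{\le1}b'\|+\sum_\pm\|\partial^{\le2}\theta_\pm\| .
\end{gather*}
Then $\e\|w\|+\|\partial^{\le1}b\|+\|\partial^{\le1}v_\pm\|\le C\mathcal E$ and $\|b''\|\le C\e\mathcal E$. All remainders below are measured in $L^2$.

For the Dirac equation, \eqref{struct} gives
\begin{align*}
\mathbb D\big(i\e^{-1}\theta_\pm\psi_\pm\big)&=i\alpha(d\theta_\pm)\psi_\pm+O(\e\mathcal E),\\
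\mathbb D\big(v_\pm e^{i\phi_\pm/\e}\big)&=-i\alpha(c_\pm)\psi_\pm+O(\e\mathcal E),\\
i\alpha(b)\psi_a&=i\alpha(b')(\psi_++\psi_-)+O(\e\mathcal E).
\end{align*}
The main terms add up to zero. Hence $\mathbb D\tilde w=f+O(\e\mathcal E)$, and $\tilde w(0)=0$.

In the current, $J(\psi_\pm,\psi_\pm)$ is real, so only the cross terms are singular:
\[
2\re J(\psi_a,w)=-\frac2\e(\theta_+-\theta_-)\im J(\psi_-,\psi_+)+O(\mathcal E).
\]
Since $J(\psi_-,\psi_+)=J(u_{-1},u_1)e^{2i\vartheta/\e}$, the right side equals $\Box b''+O(\mathcal E)$. Hence $\Box b'=g+O(\mathcal E)$.

The $L^2$ estimate for $\mathbb D$ and Lemma \ref{gain} now yield
\[
\mathcal E(t)\le C\int_0^t\big(\mathcal E+\e^{-1}\|f\|+\|g\|\big)\,dt',
\]
and Gronwall's lemma finishes the proof.
\end{proof}

The accuracy of the approximate solution absorbs the remaining loss, as in \cite{Gu}.

\begin{theorem}\label{thB}
Under the assumptions of Theorem \ref{thA} there is $\e^*>0$ such that, for $\e<\e^*$, the solution of the MD system with the given data exists and is smooth on all of $[0,T]$. It satisfies
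\[
\psi^\e-\psi_a\sim0,\qquad\A^\e-\A_a\sim0\qquad\text{on }[0,T]\times\R^3 .
\]
In particular, uniformly on $[0,T]\times\R^3$,
\[
\psi^\e=\sum_\pm e_\pm(p_{\pm,0})\,z_{\pm,0}\exp\Big(\frac i\e\phi_{\pm,0}+\frac i{\sqrt\e}\phi_{\pm,1}+i\phi_{\pm,2}\Big)+O(\sqrt\e).
\]
If the data contain only integer powers of $\e$, then $\phi_{\pm,1}=0$ and the error is $O(\e)$.
\end{theorem}

\begin{proof}
After changing $(\psi_a,\A_a)$ by terms $\sim0$, we may assume that it takes the data exactly. Then $w=\psi^\e-\psi_a$ and $b=\A^\e-\A_a$ satisfy the equations of Lemma \ref{linstab} with
\[
f=-i\alpha(b)w+O(\e^\infty),\qquad g=J(w,w)+O(\e^\infty).
\]
Consider the largest initial subinterval of $[0,T]$ on which the solution exists and $\|w\|_\infty+\|\partial b\|_\infty\le\e$. There
\[
\e^{-1}\|f\|+\|g\|\le C(\|b\|+\e\|w\|)+O(\e^\infty).
\]
Lemma \ref{linstab} and Gronwall's lemma give $\|w\|+\|\partial^{\le1}b\|=O(\e^\infty)$. On the same interval, Lemma \ref{tame} bounds $w$ and $\partial b$ in every $H^s_\e$. By interpolation, they are $O(\e^\infty)$ in every $H^s$. For small $\e$ this strictly improves the assumed bound, so by Lemma \ref{tame} the interval is all of $[0,T]$. Time derivatives are estimated from the equations. For data with integer powers only, the $Z_j$ with odd $j$ vanish.
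\end{proof}

\begin{remark}
The regime of \cite{SM} is case (II) with $Z_0=(\pm\phi,0,0)$, where $\partial_t\phi+\lambda(\nabla\phi)=0$, and with zero data for $\bar\A$. Then $\bar\A_1$ and $\phi_{\pm,1}$ vanish, $\psi^\e=O(\sqrt\e)$, and $\phi_{\pm,2}$ is the weakly nonlinear phase shift. Theorem \ref{thB} holds up to any time before the first caustic of $\phi$. The convention in (II), that only the polarized amplitudes and the mean potentials are prescribed, is needed in \cite{SM} as well. The other components are fixed by local relations such as \eqref{slave} and \eqref{p2}, which also hold at $t=0$.
\end{remark}

\section{Mixed States and Smoothing of the Fields}

We now turn to mixed states, with density operator $\gamma=\sum_n|\psi_n\rangle\langle\psi_n|$. We often drop the superscript $\e$. Define the \emph{Wigner matrix} $W$, as a function of the kinetic momentum $p$, by
\begin{equation}\label{wig}
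G(t,x,y):=e^{-iy\cdot A(t,x)}\sum_n\psi_n\big(t,x+\tfrac{\e y}2\big)\psi_n\big(t,x-\tfrac{\e y}2\big)^*=\int e^{ip\cdot y}W(t,x,p)\,dp .
\end{equation}
This is the usual Wigner matrix evaluated at $\xi=p+A(t,x)$. We have $J_\mu=\tr(\alpha_\mu G)|_{y=0}=\int\tr(\alpha_\mu W)\,dp$. We make the following assumptions, uniformly in $\e$.
\begin{itemize}
\item[(M1)] $\psi(0)$ is supported in a fixed ball. For every $s$, $\psi(0)$ and $\partial\A(0)$ are locally bounded in $H^s_\e$.
\item[(M2)] $\|\sum_nc_n\psi_n(0)\|_{H^2_\e}\le C\e^{3/2}\|c\|_{\ell^2}$ for all scalar sequences $c$.
\item[(M3)] For some $\sigma>0$, $W(0)$ is bounded in $L^2_pH^\sigma_x$, and $(\A,\partial_t\A)(0)$ is locally bounded in $H^{2+\sigma}\times H^{1+\sigma}$.
\end{itemize}
Condition (M2) is equivalent to $(1-\e^2\Delta)\gamma(0)(1-\e^2\Delta)\le C\e^3$, a weighted form of the exclusion principle. Examples are given in Remark \ref{ex}. We may assume $\sigma\le1/50$.

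Differentiating \eqref{wig} and using \eqref{md}, we find
\begin{equation}\label{weq}
\tfrac12\{\alpha^\mu,\partial_\mu G\}+\tfrac i\e[\D(-i\nabla_y),G]=S:=-i\big(\Theta^+_\mu\alpha^\mu G+\Theta^-_\mu G\alpha^\mu\big).
\end{equation}
Here $[\D(-i\nabla_y),G]$ stands for $-i[\alpha^k,\partial_{y_k}G]+[\beta,G]$, and
\begin{equation}\label{theta}
\Theta^\pm_\mu=\frac y2\cdot\Big(\int_0^1\nabla\A_\mu\big(t,x\pm\tfrac{s\e y}2\big)\,ds+\partial_\mu A(t,x)\Big).
\end{equation}
Let $\hat W(t,k,p)$ be the Fourier transform of $W$ in $x$, and let $\hat S$ be obtained from $S$ as $\hat W$ is from $G$. Then
\begin{equation}\label{four}
(\partial_t+i\Omega)\hat W=\hat S,\qquad \Omega H:=\e^{-1}\big(\D(p+\tfrac{\e k}2)H-H\D(p-\tfrac{\e k}2)\big).
\end{equation}
For a pair of signs $\iota=(\iota_1,\iota_2)$, the spectral projectors and eigenvalues of $\Omega$ are
\[
\mathbb P_\iota H=\Pi_{\iota_1}(p+\tfrac{\e k}2)H\,\Pi_{\iota_2}(p-\tfrac{\e k}2),\qquad
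\nu_\iota=\e^{-1}\big(\iota_1\lambda(p+\tfrac{\e k}2)-\iota_2\lambda(p-\tfrac{\e k}2)\big).
\]
If $\iota_1=\iota_2$, then $\nu_\iota=k\cdot\int_{-1/2}^{1/2}\omega_{\iota_1}(p+s\e k)\,ds$, and we put $\ell=|k|$. If $\iota_1\ne\iota_2$, which is the Zitterbewegung, we put $\ell=1/\e$.

\emph{In the rest of this section we assume that the solution exists on $[0,T']$, with $T'\le T$, and that}
\begin{equation}\label{boot}
\Lambda(T'):=\|\partial\A\|_{L^2(0,T';L^\infty)}+\e\|\nabla^2\A\|_{L^2(0,T';L^\infty)}\le M .
\end{equation}
Time norms are taken over $[0,T']$. Constants may depend on $M$, $T$ and (M1)--(M3), but not on $\e$ or $T'$. Our aim is to show that the bound \eqref{boot} implies compactness in the same norm. We first bound the density by weighted operator norms, as is done for the Hartree equation in \cite{La}.

\begin{lemma}\label{mom}
For every $s$ and all $t\le T'$,
\[
\|\psi\|_\infty+\|G\|_\infty+\mathcal N_s+\|\jp p^sW\|_{L^2_{x,p}}\le C_s .
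\]
\end{lemma}

\begin{proof}
Every solution of $\mathbb D_\A u=0$ satisfies
\[
\tfrac d{dt}\|u\|_{H^2_\e}\le C\big(\|\nabla\A\|_\infty+\e\|\nabla^2\A\|_\infty\big)\|u\|_{H^2_\e}.
\]
Taking $u=\sum c_n\psi_n$, we see that (M2) persists on $[0,T']$. Sobolev's inequality $\|u\|_\infty\le C\e^{-3/2}\|u\|_{H^2_\e}$ gives $|\sum c_n\psi_n(t,x)|\le C\|c\|_{\ell^2}$. By duality $|\psi|\le C$, and so $|G|\le C$. Lemma \ref{tame} now bounds $\mathcal N_s$.

By \eqref{boot} and (M3), $A$ is bounded, so $\jp p$ and $\jp{p+A}$ are comparable. Plancherel's theorem gives
\[
\|\jp p^sW\|_{L^2}\le C\e^{-3/2}\|\jp{\e\nabla}^s\gamma\|_{\rm HS}\le C\e^{-3/2}\|\gamma\|_{\rm op}^{1/2}\|\psi\|_{H^s_\e}\le C_s.\qedhere
\]
\end{proof}

Fix an even $\eta\in C^\infty_c(\R^3;\R)$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For dyadic $N\ge2$ let $P_N$ be the Fourier multiplier in $x$ with symbol $\eta_N(k)=\eta(k/N)-\eta(2k/N)$, and let $P_1$ have the symbol $\eta$.

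The next lemma is a velocity averaging estimate of the type introduced in \cite{DL1}. Semiclassical averaging lemmas for the Schr\"odinger case are due to Golse and M\"oller \cite{GM1}, \cite{GM2}.

\begin{lemma}\label{av}
For every $y\in\R^3$,
\[
\|G(\cdot,\cdot,y)\|_{L^2_tH^\sigma_x}\le C\jp y,\qquad \|S(\cdot,\cdot,y)\|_{L^1_tH^\sigma_x}\le C\jp y^2 .
\]
\end{lemma}

\begin{proof}
For the first bound it suffices to show that
\begin{equation}\label{av1}
\|P_NG(\cdot,\cdot,y)\|_{L^2_{t,x}}\le C\jp y/R,\qquad R:=N^{1/48}.
\end{equation}
By \eqref{wig} and Lemma \ref{mom}, $\|G(t,\cdot,y)\|_{H^1_\e}\le C\jp y$. This settles the cases $N=1$ and $\e N>R$. So let $N\ge2$ and $\e N\le R$. The momenta $|p|\ge R$ contribute at most $CR^{-1}\|\jp p^3W\|$. It remains to estimate $\int\varphi\,\mathbb P_\iota\hat W\,dp$ for $N/2\le|k|\le2N$, where $\varphi=\eta(p/R)e^{ip\cdot y}$.

We have $|\nabla_p\nu_\iota|\le2\ell$ and $D^2\lambda\ge\lambda^{-3}I$. Consider $\nu_\iota$ along a line parallel to $k$, within $|p|\le2R$. Its first derivative (if $\iota_1=\iota_2$) or its second derivative (if $\iota_1\neq\iota_2$) has modulus at least $c\ell R^{-3}$. Therefore
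\begin{equation}\label{sub}
\big|\{|p|\le2R:\ |\tau+\nu_\iota|\le r\ell\}\big|\le CR^4r^{1/2}\qquad(\tau\in\R,\ r>0).
\end{equation}
Put $h=\mathbb P_\iota\hat W$ and $\delta=\ell^{2/3}$, and write \eqref{four} as $(\partial_t+\delta+i\nu_\iota)h=\delta h+\mathbb P_\iota\hat S$. Extend the right side by zero outside $[0,T']$. Duhamel's formula and Plancherel's theorem in $t$ give, for fixed $k$,
\begin{align*}
\Big\|\int\varphi h\,dp\Big\|_{L^2_t}\le{}&\delta^{-1/2}\|\varphi\|_{L^2_p}\|h(0)\|_{L^2_p}
+\sup_\tau\Big\|\frac{\delta\varphi}{\delta+i(\tau+\nu_\iota)}\Big\|_{L^2_p}\|h\|_{L^2_{t,p}}\\
&+\sup_\tau\Big\|\frac{\varphi}{\delta+i(\tau+\nu_\iota)}\Big\|_{H^1_p}\|\mathbb P_\iota\hat S\|_{L^2_tH^{-1}_p}.
\end{align*}
The three coefficients are at most $CR^{3/2}\ell^{-1/3}$, $CR^2\ell^{-1/12}$ and $C\jp yR^{3/2}\ell^{-1/3}$. For the second we have summed \eqref{sub} over $r=2^j\delta/\ell$, $j\ge0$. Since $\ell\ge\max(1,N/(2R))$, each is at most $C\jp yR^3N^{-1/12}=C\jp y/R$.

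The projectors $\mathbb P_\iota$ have bounded $p$-derivatives, so they are bounded on $H_p^{-1}$. Moreover, by \eqref{theta},
\[
\|\hat S\|_{L^2_{t,k}H^{-1}_p}\le C\|\jp y^{-1}S\|_{L^2_{t,x,y}}\le C\|\partial\A\|_{L^2_tL^\infty_x}\|G\|_{L^\infty_tL^2_{x,y}}\le C .
\]
Taking the $L^2$ norm in $k$ proves \eqref{av1}.

Setting $y=0$ shows that $J$ is bounded in $L^2_tH^\sigma_x$. By the wave equation, $\partial\A$ is bounded in $L^\infty_tH_x^\sigma$. The bound on $S$ now follows from \eqref{theta}, \eqref{boot}, Lemma \ref{mom} and the inequality $\|uv\|_{H^\sigma}\le C(\|u\|_\infty\|v\|_{H^\sigma}+\|u\|_{H^\sigma}\|v\|_\infty)$.
\end{proof}

We now gain one more derivative, by using that the frequencies $\nu_\iota$ stay away from the light cone. For classical transport this is the mechanism of \cite{BGP}.

\begin{lemma}\label{smooth}
We have $\|\partial\A\|_{L^2_tH^1_x}\le C$ and
\begin{equation}\label{sm}
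\|P_N\partial\A\|_{L^2_tL^\infty_x}\le CN^{-\sigma/8}\jp{\e N}^{-1}.
\end{equation}
In particular, $\e\|\nabla^2\A\|_{L^2_tL^\infty_x}\le C\e^{\sigma/8}$.
\end{lemma}

\begin{proof}
This time let $R=N^\kappa$, where $0<\kappa\le\sigma/8$ is fixed below. If $N=1$ or $\e N>R$, then Lemma \ref{mom} with large $s$ gives $\|P_N\partial\A\|\le CN^{-4}$. By Bernstein's inequality this is sufficient. So let $N\ge2$ and $\e N\le R$.

For $|p|\le2R$ and $N/2\le|k|\le2N$ we have
\begin{equation}\label{cone}
\big||k|+\nu_\iota\big|\ge c\,\ell R^{-2}.
\end{equation}
For equal signs this holds because $|\omega_\pm(q)|\le1-cR^{-2}$ for $|q|\le3R$. For opposite signs, put $q_\pm=p\pm\e k/2$ and note that
\[
\e(|\nu_\iota|-|k|)\ge\sum_\pm\big(\lambda(q_\pm)-|q_\pm|\big)\ge c/R .
\]
Fix $\mu$ and define a linear operator $\mathcal K$ by
\[
\widehat{\mathcal KG}(k)=i\eta_N(k)\int\eta(p/R)\tr\big(\alpha_\mu(|k|+\Omega)^{-1}\hat W(k,p)\big)\,dp .
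\]
In the variables $(k/N,p)$, each derivative of $\mathbb P_\iota$ and of $|k|+\nu_\iota$ is bounded by a power of $R$, and by $\ell$ times a power of $R$, respectively. By \eqref{cone} and $\ell\ge N/(2R)$, each derivative of $(|k|+\Omega)^{-1}$ is bounded by $N^{-1}$ times a power of $R$. After integration by parts, $\mathcal K$ is therefore a convolution in $x$ and an integration in $y$, with a kernel bounded by
\[
CR^{C_0}N^2\jp{Nx}^{-4}\jp y^{-6}.
\]
Here $C_0\ge4$ is an absolute constant. We choose $\kappa=\sigma/(2C_0)$. Since $\mathcal K$ only sees frequencies $|k|\ge N/2$, we get for any $H(x,y)$
\[
\|\mathcal KH\|_\infty\le CN^{-1+\sigma/2}\|H\|_\infty,\qquad
\|\mathcal KH\|\le CN^{-1-\sigma/2}\int\|H(\cdot,y)\|_{H^\sigma}\frac{dy}{\jp y^6}.
\]
By Lemmas \ref{mom} and \ref{av} and by (M3), $\|\mathcal KG\|_\infty\le CN^{-1/2}$ and
\begin{equation}\label{Kb}
\|\mathcal KG(0)\|+\|\mathcal KG\|_{L^2_{t,x}}+\|\mathcal KS\|_{L^1_tL^2_x}\le CN^{-1-\sigma/2}.
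\end{equation}

Let $U=(\partial_t+i|\nabla|)\A_\mu$, so that $(\partial_t-i|\nabla|)U=J_\mu$. Equation \eqref{four} gives
\[
(\partial_t-i|\nabla|)(P_NU-\mathcal KG)=P_N\int\big(1-\eta(p/R)\big)\tr(\alpha_\mu W)\,dp-\mathcal KS .
\]
By Lemma \ref{mom} with large $s$, the integral is $O(N^{-2})$ in $L^2_x$. So by \eqref{Kb} and (M3), $P_NU-\mathcal KG$ solves a half-wave equation with datum in $L^2$ and source in $L^1_tL^2_x$, both of size $O(N^{-1-\sigma/2})$.

Strichartz's estimate \cite{KT} and Bernstein's inequality state that
\[
\|e^{it|\nabla|}u\|_{L^q_tL^\infty_x}\le C_qN^{3/2-1/q}\|u\|,\qquad q>2,
\]
if $u$ has frequencies in $N/2\le|k|\le2N$. We use this with $1/q=1/2-\sigma/4$, together with the energy estimate, and then add $\mathcal KG$ back. The result is
\[
\|P_NU\|_{L^2_tL^\infty_x}\le CN^{-\sigma/4},\qquad\|P_NU\|_{L^2_{t,x}}\le CN^{-1-\sigma/2}.
\]
Since $\partial_t\A_\mu=\re U$ and $|\nabla|\A_\mu=\im U$, the same bounds hold for $P_N\partial\A$. As $\e N\le N^{\sigma/8}$, this proves \eqref{sm}. The other two assertions follow by summing over $N$.
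\end{proof}

\section{The Vlasov--Maxwell Limit and further results}

The phase-space densities of electrons and positrons are
\[
f^\e_\pm(t,x,p):=\tr\big(\Pi_\pm(p)W^\e(t,x,p)\big).
\]
The limit system is the \emph{relativistic Vlasov--Maxwell system}
\begin{equation}\label{vm}
\left\{
\begin{aligned}
&\partial_tf_\pm+\omega_\pm(p)\cdot\nabla_xf_\pm+(E+\omega_\pm(p)\times B)\cdot\nabla_pf_\pm=0,\\
&\Box V=\int(f_++f_-)\,dp,\qquad\Box A=\int(\omega_+f_++\omega_-f_-)\,dp .
\end{aligned}\right.
\end{equation}
Both species enter the charge density with the same sign, because the Dirac field is not second quantized.

\begin{theorem}\label{thC}
Let $T>0$ be arbitrary, and let $(f_\pm,\A)$ be a smooth solution of \eqref{vm} on $[0,T]$, with $f_\pm$ compactly supported. Let the data for the MD system satisfy (M1)--(M3). Assume that $(f^\e_\pm,\A^\e,\partial_t\A^\e)(0)$ converges to $(f_\pm,\A,\partial_t\A)(0)$ in the sense of distributions.

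Then for all small $\e$ the solution of the MD system exists and is smooth on $[0,T]$, and its density $|\psi^\e|^2$ is uniformly bounded. As $\e\to0$,
\begin{align*}
f^\e_\pm(t)&\rightharpoonup f_\pm(t)&&\text{weakly in $L^2(\R^6)$, for every $t\in[0,T]$},\\
\Pi_\pm W^\e\Pi_\mp&\rightharpoonup0&&\text{weakly in $L^2((0,T)\times\R^6)$},\\
\partial\A^\e&\to\partial\A&&\text{strongly in $L^2(0,T;L^\infty_{\rm loc}(\R^3))$}.
\end{align*}
\end{theorem}

\begin{proof}
We localize as in Section 2 and set $M=\|\partial\A\|_{L^2(0,T;L^\infty)}+1$. Let $T_\e$ be the supremum of all $T'\le T$ such that the solution exists on $[0,T']$ and \eqref{boot} holds. By Lemmas \ref{mom} and \ref{tame}, the solution extends beyond $T_\e$. Hence either $T_\e=T$ or $\Lambda^\e(T_\e)=M$.

\emph{Step 1: compactness.} Extend $\partial\A^\e$ and $W^\e$ by zero for $t>T_\e$. For fixed $N$, the functions $P_N\partial\A^\e$ are uniformly bounded and Lipschitz on $[0,T_\e]\times\R^3$, by Lemma \ref{mom} and the wave equation. The high frequencies are uniformly small by \eqref{sm}, and $\partial\A^\e$ is supported in a fixed ball. By the Arzel\`a--Ascoli theorem, any sequence $\e\to0$ has a subsequence along which $T_\e\to T_0$ and
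\[
\partial\A^\e\to\mathbf 1_{[0,T_0]}\partial\tilde\A\ \text{ in }L^2(0,T;L^\infty),\qquad
W^\e\rightharpoonup\tilde W\ \text{ weak-$\star$ in }L^\infty_tL^2_{x,p}.
\]
The limits satisfy $\partial\tilde\A\in L^2(0,T_0;L^\infty\cap H^1)$ and $\jp p^s\tilde W\in L^\infty_tL^2_{x,p}$ for all $s$. If $T_0=0$, we go directly to Step 4.

\emph{Step 2: the limit equation.} The algebra is the same as for external fields, cf.\ \cite{GLMMS}. Multiplying \eqref{weq} by $\e$ and passing to the limit gives $[\D(p),\tilde W]=0$. So $\tilde W$ commutes with $\Pi_\pm$. Put $\tilde f_\pm=\tr(\Pi_\pm\tilde W)$. By \eqref{alg} and the moment bounds, $\tilde\A$ solves the wave equations in \eqref{vm} with the densities $\tilde f_\pm$.

Let $F_{\mu l}=\partial_\mu\tilde\A_l-\partial_l\tilde\A_\mu$. Then $F_{0l}=\tilde E_l$, and $v_kF_{kl}=(v\times\tilde B)_l$ for $v\in\R^3$. By \eqref{theta}, $\Theta^\pm_\mu\to-\frac12y_lF_{\mu l}$ in $L^2_{t,x}$ for each $y$, with norms bounded by $C|y|$. Test \eqref{weq}, in the variables $(t,x,p)$, against $\varphi\Pi_\pm(p)$, where $\varphi\in C_c^\infty([0,T_0)\times\R^6)$. The singular term drops out, since $\tr(\Pi_\pm[\D,W^\e])=0$. The test function decays rapidly in the variable $y$, so we can pass to the limit in $S$. We obtain
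\begin{equation}\label{V}
\tr(\Pi_\pm\mathcal V\tilde W)=0,\qquad\mathcal VW:=\tfrac12\{\alpha^\mu,(\partial_\mu+F_{\mu l}\partial_{p_l})W\},
\end{equation}
with the initial value $\tilde f_\pm(0)=f_\pm(0)$.

Put $H^\mu=\frac12\{\alpha^\mu,\Pi_\pm\}$. As $\tilde W$ commutes with $\Pi_\pm$, \eqref{alg} gives $\tr(H^0\tilde W)=\tilde f_\pm$ and $\tr(H^k\tilde W)=\omega_{\pm,k}\tilde f_\pm$. No further term arises when $H^\mu$ is moved under $\partial_{p_l}$. Indeed, $\partial_{p_l}\Pi_\pm$ has vanishing diagonal blocks, so $\tr((\partial_{p_l}H^0)\tilde W)=0$. Also $F_{kl}\partial_{p_l}H^k=\frac12F_{kl}\partial_{p_l}\omega_{\pm,k}=0$, since $F_{kl}$ is antisymmetric and $\omega_\pm$ is a gradient. Thus \eqref{V} is the Vlasov equation in \eqref{vm}.

\emph{Step 3: uniqueness.} Let $Y_\pm=E+\omega_\pm\times B$, and define $\tilde Y_\pm$ likewise. The functions $g_\pm=\jp p^2(\tilde f_\pm-f_\pm)\in L^\infty_tL^2_{x,p}$ vanish initially and solve
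\[
(\partial_t+\omega_\pm\cdot\nabla_x+\tilde Y_\pm\cdot\nabla_p)g_\pm=\frac{2p\cdot\tilde Y_\pm}{\jp p^2}g_\pm-\jp p^2(\tilde Y_\pm-Y_\pm)\cdot\nabla_pf_\pm .
\]
We use the renormalization theorem of \cite{DL2}. For a divergence-free vector field in $L^1_t(L^\infty\cap H^1_{\rm loc})$, it implies that an $L^\infty_tL^2$ solution with zero datum and source $h\in L^1_tL^2$ has norm at most $\int_0^t\|h\|\,dt'$. By Step 1 it applies here. Together with the wave energy estimate, it shows that $d=\sum_\pm\|g_\pm\|+\|\partial(\tilde\A-\A)\|$ satisfies
\[
d(t)\le C\int_0^t(1+\|\partial\tilde\A\|_\infty)\,d\,dt'.
\]
Hence $(\tilde f_\pm,\tilde\A)=(f_\pm,\A)$ on $[0,T_0]$.

\emph{Step 4: conclusion.} By Steps 1 and 3 and the last assertion of Lemma \ref{smooth},
\[
\Lambda^\e(T_\e)\to\|\partial\A\|_{L^2(0,T_0;L^\infty)}\le M-1 .
\]
So $T_\e=T$ eventually. Since the sequence was arbitrary, $T_\e=T$ for all small $\e$, and $f_\pm^\e$, $\Pi_\pm W^\e\Pi_\mp$, $\partial\A^\e$ converge without extraction. Finally, the tested equation in Step 2 bounds $\frac d{dt}\iint f^\e_\pm\varphi\,dx\,dp$ in $L^2(0,T)$ for each $\varphi\in C_c^\infty(\R^6)$. This gives weak convergence at every time.
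\end{proof}

For spin-unpolarized data we also obtain strong convergence with a rate.

\begin{corollary}\label{rate}
In Theorem \ref{thC}, put $W^0=\frac12(f_+\Pi_++f_-\Pi_-)$. Suppose that
\[
\|\jp p^2(W^\e-W^0)(t)\|_{L^2(\R^6)}+\|\partial^{\le1}(\A^\e-\A)(t)\|_{L^2(|x|\le r)}=O(\e)\quad\text{for every }r
\]
at $t=0$. Then the same holds uniformly for $t\in[0,T]$.
\end{corollary}

\begin{proof}
The matrix $\mathcal VW^0$ lies in the span of $I,\alpha^k,\beta$. By \eqref{alg}, its diagonal blocks are multiples of $\Pi_\pm$. Their traces vanish by \eqref{vm}, so the blocks vanish. Hence $\mathcal VW^0+i[\D,W^1]=0$ for some smooth, compactly supported $W^1$. Let $G^a$ correspond to $W^0+\e W^1$ as in \eqref{wig}. It is a Schwartz function of $y$.

Write $S[\A]G$ for the right side of \eqref{weq}. Taylor's formula in \eqref{theta} shows that $G^a$ solves \eqref{weq}, with the potential $\A$, up to $O(\e)$ in $\mathcal H=L^2_xH^2_y$. So $G^\e-G^a$ solves \eqref{weq} with the right side
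\[
S[\A^\e](G^\e-G^a)+S[\A^\e-\A]G^a+O(\e).
\]
The operator $S[\A^\e]$ is skew-adjoint on $L^2_{x,y}$. The first and second $y$-derivatives of its coefficients are bounded by $C(\|\partial\A^\e\|_\infty+\e\|\nabla^2\A^\e\|_\infty)$, which is bounded in $L^2_t$. Furthermore,
\[
\|S[\A^\e-\A]G^a\|_{\mathcal H}\le C\|\partial(\A^\e-\A)\|+C\e\|\nabla^2(\A^\e-\A)\|,
\]
and the last term is $O(\e)$ in $L^2_t$ by Lemma \ref{smooth}. Finally, $\|\Box(\A^\e-\A)\|\le C\|G^\e-G^a\|_{\mathcal H}+C\e$. The claim follows from Gronwall's lemma for $\|G^\e-G^a\|_{\mathcal H}+\|\partial(\A^\e-\A)\|$.
\end{proof}

\begin{remark}\label{ex}
Every smooth classical datum with $0\le f_\pm(0)\in C_c^\infty(\R^6)$ arises in this way. Take a real, even $g\in C^\infty_c(\R^3)$ with $\|g\|=1$, and put
\begin{gather*}
g_{q,\xi}(x)=\e^{-3/4}g\big((x-q)/\sqrt\e\big)e^{i\xi\cdot x/\e},\\
\gamma^\e(0)=\iint|g_{q,\xi}\rangle\langle g_{q,\xi}|\otimes W^0\big(0,q,\xi-A(0,q)\big)\,dq\,d\xi .
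\end{gather*}
The spectral decomposition of $\gamma^\e(0)$ defines the $\psi^\e_n(0)$. For the potentials we use the classical data. Then (M1) is immediate. Condition (M2) follows from the identity $\iint|\langle g_{q,\xi},u\rangle|^2dq\,d\xi=(2\pi\e)^3\|g\|^2\|u\|^2$, applied to $g$ and its derivatives. The usual Wigner matrix of $\gamma^\e(0)$ is the convolution of the symbol with an even Schwartz function of integral one and width $\sqrt\e$. Hence $W^\e(0)=W^0(0)+O(\e)$ in the Schwartz class, which gives (M3) and the hypothesis of Corollary \ref{rate}. If the classical data satisfy \eqref{gauge}, so do the quantum data after adding $(-\Delta)^{-1}(\rho^\e-\rho)(0)=O(\e)$ to $V(0)$.
\end{remark}

\begin{remark}
If $f_-(0)=0$ and the constraints hold, then \eqref{vm} is the usual one-species relativistic Vlasov--Maxwell system. The preprint \cite{OA} states that this system has a global smooth solution for all smooth admissible data with compactly supported particle density, and with fields of finite energy whose derivatives of all orders are bounded. Granting that result, Theorem \ref{thC} and Corollary \ref{rate} hold for such data for \emph{every} $T>0$. In particular, the lifespan of the corresponding large solutions of the MD system tends to infinity as $\e\to0$. None of the proofs above depends on \cite{OA}.
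\end{remark}

\begin{thebibliography}{99}
\bibitem{BP} I. Ben-Porat, \emph{From the Maxwell--Schr\"odinger equation to the Euler--Maxwell equation in the semiclassical limit}, arXiv:2610.11199.
\bibitem{BGP} F. Bouchut, F. Golse, C. Pallard, \emph{Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system}, Rev. Mat. Iberoamericana 20 (2004).
\bibitem{CB} Y. Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford Univ. Press, 2009.
\bibitem{DL1} R. DiPerna, P.-L. Lions, \emph{Global weak solutions of Vlasov--Maxwell systems}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{DL2} R. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
\bibitem{DR} P. Donnat, J. Rauch, \emph{Dispersive nonlinear geometric optics}, J. Math. Phys. 38 (1997).
\bibitem{FST} M. Flato, J. Simon, E. Taflin, \emph{Asymptotic completeness, global existence and the infrared problem for the Maxwell--Dirac equations}, Mem. Amer. Math. Soc. 127 (1997).
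\bibitem{FB} Y. Four\`es-Bruhat, \emph{Th\'eor\`emes d'existence en m\'ecanique des fluides relativistes}, Bull. Soc. Math. France 86 (1958).
\bibitem{GMMP} P. G\'erard, P. Markowich, N. Mauser, F. Poupaud, \emph{Homogenization limits and Wigner transforms}, Comm. Pure Appl. Math. 50 (1997).
\bibitem{GS} R. Glassey, W. Strauss, \emph{Singularity formation in a collisionless plasma could occur only at high velocities}, Arch. Rational Mech. Anal. 92 (1986).
\bibitem{GLMMS} F. Golse, N. Leopold, N. Mauser, J. M\"oller, C. Saffirio, \emph{The semi-classical limit from the Dirac equation with time-dependent external electromagnetic field to relativistic Vlasov equations}, arXiv:2512.17849.
\bibitem{GM1} F. Golse, J. M\"oller, \emph{Quantum velocity averaging (or not...) in the semiclassical regime}, arXiv:2503.09924.
\bibitem{GM2} F. Golse, J. M\"oller, \emph{Velocity averaging for the Wigner equation with electromagnetic fields}, arXiv:2609.21885.
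\bibitem{GM3} F. Golse, J. M\"oller, \emph{The Dirac equation in the classical limit: a duality approach to a convergence rate}, arXiv:2610.34086.
\bibitem{Gr} E. Grenier, \emph{Semiclassical limit of the nonlinear Schr\"odinger equation in small time}, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{Gro} L. Gross, \emph{The Cauchy problem for the coupled Maxwell and Dirac equations}, Comm. Pure Appl. Math. 19 (1966).
\bibitem{Gu} O. Gu\`es, \emph{D\'eveloppement asymptotique de solutions exactes de syst\`emes hyperboliques quasilin\'eaires}, Asymptotic Anal. 6 (1993).
\bibitem{Je} P.-Y. Jeanne, \emph{Optique g\'eom\'etrique pour des syst\`emes semi-lin\'eaires avec invariance de jauge}, M\'em. Soc. Math. Fr. 90 (2002).
\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch, \emph{Transparent nonlinear geometric optics and Maxwell--Bloch equations}, J. Differential Equations 166 (2000).
\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
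\bibitem{KS} S. Klainerman, G. Staffilani, \emph{A new approach to study the Vlasov--Maxwell system}, Commun. Pure Appl. Anal. 1 (2002).
\bibitem{La} L. Lafleche, \emph{Propagation of moments and semiclassical limit from Hartree to Vlasov equation}, J. Stat. Phys. 177 (2019).
\bibitem{LS} N. Leopold, C. Saffirio, \emph{Derivation of the Vlasov--Maxwell system from the Maxwell--Schr\"odinger equations with extended charges}, arXiv:2308.16074.
\bibitem{Le} J. Leray, \emph{Hyperbolic Differential Equations}, Institute for Advanced Study, Princeton, 1953.
\bibitem{LP} P.-L. Lions, T. Paul, \emph{Sur les mesures de Wigner}, Rev. Mat. Iberoamericana 9 (1993).
\bibitem{MM} P. Markowich, N. Mauser, \emph{The classical limit of a self-consistent quantum-Vlasov equation in 3D}, Math. Models Methods Appl. Sci. 3 (1993).
\bibitem{MS} N. Mauser, S. Selberg, \emph{Convergence of the Dirac--Maxwell system to the Vlasov--Poisson system}, Comm. Partial Differential Equations 32 (2007).
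\bibitem{OA} OpenAI, \emph{Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system}, preprint, September 2026, github.com/openai/math.
\bibitem{Sa} T. Salvi, \emph{Semi-classical limit of the massive Klein--Gordon--Maxwell system toward the relativistic Euler--Maxwell system via an adapted modulated energy method}, arXiv:2502.06622.
\bibitem{SM} C. Sparber, P. Markowich, \emph{Semiclassical asymptotics for the Maxwell--Dirac system}, J. Math. Phys. 44 (2003); arXiv:math-ph/0305009.
\bibitem{Sp} H. Spohn, \emph{Semiclassical limit of the Dirac equation and spin precession}, Ann. Physics 282 (2000).
\end{thebibliography}

\end{document}
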